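% Claude. Autonomous unpublished manuscript
\documentstyle{amsppt}
\TagsOnRight
\define\e{\varepsilon}
\define\pa{\partial}
\define\Op{\operatorname{Op}}
\define\tr{\operatorname{tr}}
\define\sgn{\operatorname{sgn}}
\define\wh{\widehat}
\define\wt{\widetilde}
\define\ov{\overline}

\topmatter
\title Two-Dimensional Schr\"odinger Operators in a Periodic \\
Magnetic Field and Random Unitary Matrices
\endtitle
\rightheadtext{Periodic magnetic fields and random unitary matrices}
\endtopmatter

\document

\head\S1.\enspace Exactly solvable levels and generic spectra\endhead

The spectrum of the two-dimensional Schr\"odinger operator
$$
L=\tfrac12(-i\nabla-A)^2+V,\qquad H=\pa_1A_2-\pa_2A_1,\tag1
$$
with doubly periodic magnetic field $H$ and potential $V$ depends in an
essential way on the flux $[H]$ through an elementary cell. This paper
deals with the integer topologically nontrivial case $[H]=2\pi m$,
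$m\ge1$. For each quasi-momentum $p$ we then have an elliptic operator
in a line bundle of degree $m$ over a flat torus, with eigenvalues
$\e_0(p)\le\e_1(p)\le\dots$. For constant $H$ and $V$ these are the
Landau levels, each repeated $m$ times. One would like to know when this
degeneracy survives, and what takes its place when it does not.

\subhead I. Exactly solvable levels\endsubhead
Dubrovin and Novikov \cite{DN} showed that the ground level of the Pauli
operator keeps its full degeneracy in any periodic field. Novikov and
Veselov \cite{NV} used chains of Laplace transformations to construct
operators with two such levels. In a constant field, nonconstant
potentials preserving a Landau level were found by Danilov \cite{Dl},
while for a generic potential no level survives \cite{Kl}.

\subhead II. High zones of generic operators\endsubhead
The generic case was taken up by Novikov \cite{N}. Here the $j$th
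eigenfunctions form a line bundle $\eta_j$ over the torus of
quasi-momenta. In \cite{NV, \S2} the Chern classes $c_1(\eta_j)$ are
described as random, and the problem of their behavior as $j\to\infty$
is posed. Behind it stands the question of what the spectrum looks like
at high energy $\e$.

If $H$ is constant, the spectrum consists of narrow clusters, to which
the averaging method \cite{We} applies. Otherwise $L$ differs from the
Landau operator by a term of order $\sqrt\e$. This is much larger than
the distance between the Landau levels, and perturbation theory fails.
The closest earlier work is that of Morin and Rivi\`ere \cite{MR}. They
proved that all high eigenfunctions equidistribute if the averages of
$H$ along closed geodesics are positive, by analyzing angular
neighborhoods of width $\e^{-1/4}$ of the rational directions. Their
theorem does not locate the eigenvalues.

\subhead III. Level spacings\endsubhead
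The spacings of high eigenvalues are expected to be Poissonian for
generic integrable systems \cite{BT}, and to follow random matrix theory
for generic chaotic ones \cite{BGS}. For individual operators there are
theorems on the pair correlation of flat tori \cite{Sa, EMM}, on Zoll
surfaces \cite{UZ}, and on point scatterers (see \cite{Lu}). Random
matrix behavior has been proved for smoothed counting functions in
ensembles of surfaces or of perturbations \cite{Ru, Mo}. We know of no
earlier example of a single Schr\"odinger operator with smooth
coefficients on a compact manifold whose spacing distribution was proved
to be that of a nontrivial random matrix ensemble.

In the present paper we show that the high spectrum of (1) is governed
by an explicit unitary $m\times m$ matrix, an ordered product over all
rational directions of the lattice. As the energy grows, this matrix
becomes uniformly distributed in $PU(m)$. The main result follows:
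{\it for almost every real-analytic field of flux $2\pi m$, and also for
some explicit fields, the spacings of the numbers $\e_j(p)$ have exactly
the distribution of Dyson's circular unitary ensemble of size $m$.} This
holds although the geodesic flow is integrable. We also find the widths
of the high zones and, for $m=1$ and $H>0$, their Chern classes.

Two limitations should be stated at once. The sine-kernel (GUE) law
arises only if one lets $m\to\infty$ after the energy. The problem of
the Chern classes for $m\ge2$ is not solved here.

\head\S2.\enspace Magnetic translations. The circular ensemble\endhead

Let $H$ and $V$ be smooth, real, and periodic with respect to a lattice
$\Lambda$. A dilation only multiplies the spectrum by a constant, so we
assume that the mean of $H$ is $1$ and the cell has area $2\pi m$. We
also assume that the mean of $V$ is $0$. Write
$$
x^\perp=(-x_2,x_1),\qquad \zeta\wedge\zeta'=\zeta^\perp\cdot\zeta',
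\qquad H=\sum_{\zeta\in\Lambda^*}\wh H(\zeta)e^{i\zeta\cdot x},
$$
and fix a basis $b_1,b_2$ of the reciprocal lattice $\Lambda^*$ with
$b_1\wedge b_2=2\pi/m$. We use the gauge $A=\frac12x^\perp+a$, where $a$
is periodic, has zero mean, and $\operatorname{div}a=0$. Put
$$
\Pi=-i\nabla-\tfrac12x^\perp,\qquad L_0=\tfrac12\Pi^2,\qquad
X=x-\Pi^\perp,\qquad U_\zeta=e^{i\zeta\cdot X}.
$$
Then $[\Pi_1,\Pi_2]=i$, the guiding center $X$ commutes with $\Pi$, and
$$
U_\zeta\psi(x)=e^{i\zeta\cdot x/2}\psi(x+\zeta^\perp),\qquad
U_\zeta U_{\zeta'}=e^{i\zeta\wedge\zeta'/2}U_{\zeta+\zeta'}.\tag2
$$
The $U_\zeta$ with $\zeta\in m\Lambda^*$ are the magnetic translations
by the periods.

\definition{Definition} The space $\Cal H_p$ of {\it magnetic Bloch
functions\/} consists of the locally square integrable $\psi$ with
$U_{mb_k}\psi=e^{ip_k}\psi$, $k=1,2$. The eigenvalues of $L$ in
$\Cal H_p$ are denoted by $\e_j(p)$, $j\ge0$. The {\it width of the
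$j$th zone\/} is $\Delta_j=\max_p\e_j-\min_p\e_j$.
\enddefinition

The Landau levels have multiplicity $m$ in $\Cal H_p$, so the
Stone--von Neumann theorem gives
$$
\Cal H_p=\Cal L_2(\Bbb R)\otimes\Bbb C^m,\qquad
e^{i\zeta\cdot x}=e^{i\zeta\cdot\Pi^\perp}\otimes U_\zeta
\quad(\zeta\in\Lambda^*).\tag3
$$
Here $\Pi$ acts irreducibly in the first factor, where $L_0$ is the
harmonic oscillator. We denote its normalized eigenfunctions by $h_n$.
The $U_\zeta$ are now $m\times m$ matrices. If $\xi\wedge\xi'=2\pi/m$,
then $U_\xi$ and $U_{\xi'}$ are the clock and shift matrices, up to
scalar factors and a unitary conjugation. In particular, for primitive
$\xi$ the eigenvalues of $U_\xi$ form a regular $m$-gon. For
$\zeta=m(k_1b_1+k_2b_2)$, the matrix $U_\zeta$ is the scalar
$\pm e^{i(k_1p_1+k_2p_2)}$.

For $M\in U(m)$, let $\dots\le\mu_0\le\mu_1\le\dots$ be all real $\mu$
such that $e^{-2\pi i\mu}$ is an eigenvalue of $M$, taken with
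multiplicity. Thus $\mu_{k+m}=\mu_k+1$. For a bounded continuous
function $F$ on $\Bbb R^d$ put
$$
\Gamma_F(M)=\frac1m\sum_{k=1}^m
F\bigl(m(\mu_{k+1}-\mu_k),\dots,m(\mu_{k+d}-\mu_{k+d-1})\bigr).
$$
This is a continuous class function on $PU(m)$.

\definition{Definition} Let $s_j=m(\e_{j+1}(p)-\e_j(p))$. The spectrum
has {\it $\operatorname{CUE}(m)$ statistics\/} if, for all $d$ and $F$,
$$
\lim_{N\to\infty}\frac1N\sum_{j<N}F(s_j,\dots,s_{j+d-1})
=\int_{U(m)}\Gamma_F(M)\,dM,\tag4
$$
where $dM$ is the Haar probability measure \cite{Dy}.
\enddefinition

\example{Example} For $m=2$, (4) implies that the spacings have the
limit density $\sin^2(\pi s/2)$ on $[0,2]$, so the levels repel
quadratically. As $m\to\infty$, the right-hand side of (4) tends to the
GUE spacing law \cite{KS}.
\endexample

\head\S3.\enspace The monodromy matrix. Main results\endhead

In the mean field, a particle of energy $R^2/2$ has velocity $Re(t)$,
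where $e(t)=(\cos t,-\sin t)$. The letter $\xi$ will always denote a
primitive vector of $\Lambda^*$. The {\it resonant time\/}
$t_\xi\in[0,2\pi)$ is defined by $e(t_\xi)^\perp=\xi/|\xi|$. At this
moment the particle moves along a lattice line and feels the averaged
field $H_\xi(\xi\cdot x)$, where
$$
H_\xi(\sigma)=\sum_{r\in\Bbb Z}\wh H(r\xi)e^{ir\sigma}.
$$
Put
$$
Y_\xi(\sigma)=\sigma+\sum_{r\ne0}\frac{\wh H(r\xi)}{ir}e^{ir\sigma},
\qquad g(r\xi)=\frac1{2\pi}\int_0^{2\pi}e^{-irY_\xi(\sigma)}\,d\sigma.
\tag5
$$
Since $Y_{-\xi}(\sigma)=-Y_\xi(-\sigma)$, this defines a function $g$ on
$\Lambda^*$.

\definition{Definition} The {\it kick\/} at $\xi$ is the Hermitian
matrix
$$
\Phi_\xi=\sqrt{2\pi R}\,\sum_{r\ne0}g(r\xi)\,(ir|\xi|)^{-3/2}\,
e^{ir|\xi|R}\,U_\xi^r,\tag6
$$
with the principal branch of the power. The {\it monodromy matrix\/} is
$$
M_n=\prod_\xi\exp(i\Phi_\xi),\qquad R=R_n=\sqrt{2n+1},\tag7
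$$
where factors with larger $t_\xi$ stand on the left.
\enddefinition

\proclaim{Lemma 1} {\rm a)} If the $H_\xi$ are bounded below by a
positive constant, then $g(\zeta)=O(|\zeta|^{-\infty})$.

{\rm b)} If $d=\|H_\xi-1\|_{C^1}\le1/2$, then
$g(r\xi)=-\wh H(r\xi)+O(d^2)$ uniformly in $r\ne0$.

{\rm c)} If $Y_\xi$ is changed by at most $d$, then $\Phi_\xi$ changes
by $O(\sqrt{Rd})$.
\endproclaim

\demo{Proof} If $H_\xi>0$, let $\sigma(Y)$ be the inverse of $Y_\xi$.
The $g(r\xi)$ are the Fourier coefficients of
$\sigma'(Y)=1/H_\xi(\sigma(Y))$. In case a),
$\|\sigma'-1\|_{C^k}\le C_k\|H_\xi-1\|_{C^k}=O(|\xi|^{-\infty})$. In
case b), $\sigma'(Y)=2-H_\xi(Y)+O(d^2)$. In case c), $g(r\xi)$ changes
by at most $\min(2,|r|d)$, and we sum with the weight $|r|^{-3/2}$.
\enddemo

Comparing $H$ with the constant field, we see from c) that
$\sum\|\Phi_\xi\|<\infty$. So the product (7) converges.

\proclaim{Theorem 1} Fix $\Lambda$, $m$, $p$, and constants
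$C_0,\rho>0$. For each pair $\pm\zeta$, where
$\zeta=k_1b_1+k_2b_2\ne0$, choose the coefficient
$\wh H(\zeta)=\ov{\wh H(-\zeta)}$ independently and uniformly in the
disk $|z|\le C_0e^{-\rho(|k_1|+|k_2|)}$. Then almost every field $H$ has
the following property\/\rom: for every smooth periodic $V$, the
spectrum of $L$ in $\Cal H_p$ has $\operatorname{CUE}(m)$ statistics.
\endproclaim

Every real-analytic field of mean $1$ lies in one of these products of
disks. The field need not be positive or close to a constant. It is
chosen once, and (4) involves no averaging over $H$ or $p$. In fact
randomness can be dispensed with.

\proclaim{Theorem 2} Let $m$ be prime, let $p=(1,0)$, and, before the
dilation, let $\Lambda=2\pi\Bbb Z^2$ \rom(with the standard basis
$b_1,b_2$\rom) and
$$
H=\frac m{2\pi}\Bigl(1+\frac13e^{\cos x_2}\cos(x_1+\sin x_2)\Bigr).\tag8
$$
Then for every smooth periodic $V$, for instance $V=0$, the spectrum of
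$L$ in $\Cal H_p$ has $\operatorname{CUE}(m)$ statistics.
\endproclaim

For positive fields the monodromy determines every high eigenvalue,
together with its number. Since $\tr U_\xi^r=0$ unless $m$ divides $r$,
we have
$$
\Theta(R,p):=\frac1{2\pi}\sum_\xi\tr\Phi_\xi
=m\sqrt{\frac{2R}\pi}\sum_{0\ne\zeta\in m\Lambda^*}
\frac{g(\zeta)U_\zeta}{|\zeta|^{3/2}}
\cos\Bigl(|\zeta|R-\frac{3\pi}4\Bigr).\tag9
$$
As $\det M_n=e^{2\pi i\Theta}$, the sequence $\mu_k=\mu_k(M_n)$ has a
unique numbering for which $\mu_0+\dots+\mu_{m-1}=-\Theta(R_n,p)$.

\proclaim{Theorem 3} Let $H$ and $V$ be smooth and $H>0$. There is an
absolute constant $c>0$ such that, for every $T$,
$$
\e_{mn+k}(p)=n+\tfrac12+\mu_k(M_n)+O(n^{-c}),\qquad n\to\infty,\tag10
$$
uniformly in $p$ and in the $k$ for which $|\mu_k(M_n)|\le T$.
\endproclaim

\proclaim{Corollary 1} If $H>0$, then uniformly in $p$
$$
m\,\e_j(p)=j-\Theta\bigl(\sqrt{2j/m},p\bigr)+O(1).\tag11
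$$
Suppose that $g(\zeta)g(2\zeta)\ne0$ for some nonzero
$\zeta\in m\Lambda^*$\rom; this holds for an open dense set of positive
fields. Then $\Delta_j\asymp j^{1/4}$, and the spectrum of $L$ in
$\Cal L_2(\Bbb R^2)$ has only finitely many gaps.
\endproclaim

Thus the property $\Delta_j\to0$ stated in \cite{NV, \S2}, which follows
from (10) when $H$ is constant, fails for a generic positive field. For
a weak modulation in one variable, growing widths are familiar from
first order perturbation theory \cite{PV}.

\proclaim{Corollary 2} If $m=1$ and $H>0$, then
$\e_{j+1}(p)-\e_j(p)\to1$ uniformly in $p$. For all large $j$ the bundle
$\eta_j$ is defined and has the Chern class of a Landau level.
\endproclaim

\remark{Remark} The product (7) resembles the kicked Harper map (see
\cite{Da}), but it has infinitely many kicks and they are produced by a
static field. Its uniform distribution is akin to that of random walks
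on compact groups \cite{KI} and of the Rudin--Shapiro matrix products
\cite{Ro}. As in those papers, we prove it one representation at a time.
\endremark

\head\S4.\enspace Passage through the resonances. Quasimodes\endhead

We assume $H>0$ until Proposition 2. Let $n$ be large, and put
$$
R=R_n,\qquad E=R^2/2,\qquad h=h_n,\qquad
\omega=R^{-\delta},\qquad K=\omega^{-\delta}.
$$
Exponents denoted by $C$ are absolute constants independent of $\delta$.
The number $\delta>0$ is fixed, and small in comparison with all of
them. All estimates are uniform in $p$ and $\xi$.

We discard the Fourier coefficients of $H$ and $V$ with $|\zeta|>K/2$.
By the minimax principle, the eigenvalues below $R^2$ change by
$O(R^{-\infty})$. By Lemma 1c), so do $M_n$, $\Theta$, and the $\mu_k$.
The truncated fields are bounded in $C^\infty$ uniformly in $n$, and $H$
stays bounded below by a positive constant. From now on only the $t_\xi$
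with $|\xi|\le K$ are called resonant. There are $O(K^2)$ of them, at
mutual distances at least $\operatorname{const}\cdot K^{-2}$.

\subhead I. Symbols\endsubhead
We need an elementary form of the magnetic calculus (cf.\
\cite{MP, MR}). A {\it symbol\/} is a smooth function $c(x,w)$ that is
periodic in $x$ and vanishes for $|w|\ge2$. Let $\|c\|$ be its $C^{20}$
norm. We put
$$
c=\int\check c(x,y)e^{iy\cdot w}\,dy,\qquad
\Op(c)=\int\check c(x,y)W_y\,dy,\qquad W_y=e^{iy\cdot\Pi/R}.
$$
The $W_y$ are unitary, so $\Op(c)=O(\|c\|)$. We use polar coordinates
$w=|w|e(t)$, so that $\pa_t=-w^\perp\cdot\nabla_w$. By $\langle c\rangle$
we denote the mean of $c$ over $x$ and over the circle $|w|=1$.

\proclaim{Lemma 2} In the operator norm,
$$
\gather
\Op(c)^*=\Op(\ov c)+O(\|c\|/R),\quad
\Op(c)\Op(c')=\Op(cc')+O(\|c\|\,\|c'\|/R),\tag12\\
\Op(c)\Pi=R\Op(wc)+O(\|c\|/R),\tag13\\
L\Op(c)-\Op(c)L_0=\Op(\Cal Pc)+O(\|c\|/R),\tag14
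\endgather
$$
where
$$
\Cal P=Rw\cdot(-i\nabla_x-a)-i\pa_t+\tfrac12(-i\nabla_x-a)^2+V.
$$
If $c$ depends only on $|w|$, then
$$
\Op(c)=c(|\Pi|/R)+O(\|c\|R^{-3}).\tag15
$$
For any symbol $c$ and unit vectors $u,u'\in\Bbb C^m$,
$$
\langle h\otimes u,\Op(c)(h\otimes u')\rangle
=\langle c\rangle\langle u,u'\rangle+O(\|c\|R^{-1/2}).\tag16
$$
\endproclaim

\demo{Proof} For a function $b(x)$ we have
$W_yb(x)=b(x+y/R)W_y$, and
$W_yW_{y'}=e^{-iy\wedge y'/(2R^2)}W_{y+y'}$. This gives (12). The same
proof works if one factor depends only on $x$, or only on $x$ and one
component of $w$, with compact support in that component.

Both $\Pi W_y$ and $W_y\Pi$ equal $-iR\nabla_yW_y+O(|y|/R)$.
Integration by parts gives (13). Together with the exact identities
$$
Lb=bL_0+\bigl((-i\nabla-a)b\bigr)\cdot\Pi
+\bigl(\tfrac12(-i\nabla-a)^2b+Vb\bigr),
$$
$$
\int\check c\,[L_0,W_y]\,dy=\Op(-i\pa_tc),\tag17
$$
it also gives (14). Identity (17) holds because $L_0$ rotates $\Pi$.

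The function
$\ell(r)=\langle h,e^{iy\cdot\Pi}h\rangle$, $r=|y|$, is the Laguerre
function $e^{-r^2/4}L_n(r^2/2)$. It satisfies
$\ell''+\ell'/r+(R^2-r^2/4)\ell=0$ and $|\ell|\le1$. Hence, for
$d=\ell-J_0(Rr)$, the derivative of $({d'}^2+R^2d^2)^{1/2}$ is at most
$r^2/4$. Therefore
$$
|\ell(r)-J_0(Rr)|\le r^3/(12R).\tag18
$$
By (17), a radial symbol gives an operator that is diagonal in the basis
$h_{n'}$. Applying (18) to each $n'$, we get (15).

To prove (16), expand $\check c$ in a Fourier series in $x$ and use (3).
The term $\zeta=0$ gives the main term, since $J_0(|y|)$ is the mean of
$e^{iy\cdot e(t)}$. For $\zeta\ne0$, the matrix element of
$e^{i\zeta\cdot x}W_y$ has modulus at most $|\ell(|y/R-\zeta^\perp|)|$.
This is $O(R^{-1/2}(1+|y|+|\zeta|)^3)$, by (18) if $|y|\le R|\zeta|/2$
and trivially otherwise. Summation completes the proof.
\enddemo

Fix a cutoff $0\le\chi_0(|w|)\le1$ that is supported in
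$1/2\le|w|\le2$ and equals $1$ near $|w|=1$. For a $\Bbb C^m$-valued
function $c(x,t)=\sum c_l(x,t)u_l$, where $u_l$ is a fixed orthonormal
basis, put
$$
I[c]=\sum_l\Op(\chi_0c_l)(h\otimes u_l).
$$
Call $c$ {\it tame\/} if $\|c\|=O(\omega^{-C})$. Write $\simeq$ for
equality up to a vector of norm $O(R^{-1/4}\omega^{-C})$. By (12) and
(16), for tame $c,c'$ we have
$$
\langle I[c],I[c']\rangle=\langle\ov c\cdot c'\rangle
+O(R^{-1/2}\omega^{-C}).\tag19
$$
For the same reason, $\Op(c)(h\otimes u)\simeq0$ if $c$ is a tame symbol
vanishing on $|w|=1$.

\subhead II. A single resonance\endsubhead
Fix $\xi$ and put
$$
e_\xi=e(t_\xi),\qquad\nu=\xi/|\xi|,\qquad s=\nu\cdot x,\qquad
\theta=t-t_\xi,
$$
so that $e(t)=e_\xi\cos\theta-\nu\sin\theta$. The part of $a$ with
frequencies in $\Bbb Z\xi$ is $a_\xi=-\alpha(s)e_\xi$. Here $\alpha$ is
periodic with zero mean, and $\alpha'(s)=H_\xi(|\xi|s)-1$. Let $\beta$
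be the primitive of $\alpha$ whose mean equals that of $\alpha^2/2$. Put
$$
\phi_\xi=\beta(s)\cot\theta,\qquad\phi=\sum\phi_\xi.
$$
Both $a_\xi$ and $\phi_\xi$ depend only on the pair $\pm\xi$, and the
sum is over such pairs. We have
$$
\nabla\phi_\xi-a_\xi=\frac{\alpha(s)}{\sin\theta}\,e(t)^\perp,
\qquad\text{hence}\qquad w\cdot(\nabla\phi_\xi-a_\xi)=0.\tag20
$$

Let $u$ be a unit vector with $U_\xi u=e^{i|\xi|\kappa}u$. Realize the
first factor in (3) so that $e_\xi\cdot\Pi=q$, $\nu\cdot\Pi=-i\pa_q$,
and $h$ is the usual Hermite function. On $\Cal L_2(\Bbb R)\otimes u$, a
periodic function $b(s)$ acts as multiplication by $b(\kappa+q)$. Put
$$
\gather
q=R\cos\vartheta\quad(\vartheta>0),\qquad P(q)=\sqrt{R^2-q^2},\\
S_0(q)=\int_q^RP,\qquad\Sigma=S_0-\frac\pi4,\qquad
\Cal A=\sqrt{\frac2{\pi P}}.
\endgather
$$

\proclaim{Lemma 3} If $c(s,\theta)$ is tame and supported in
$\omega\le|\theta|\le2\omega$, then
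$$
I[cu]\simeq\frac{\Cal A}2\sum_\pm c(\kappa+q,\pm\vartheta)\,
e^{\pm i\Sigma}\otimes u.
$$
\endproclaim

\demo{Proof} On $|w|=1$ write $c=c_0+c_1\,w\cdot\nu$, where $c_0,c_1$
are functions of $s$ and $w\cdot e_\xi$. Thus
$c(s,\pm\vartheta)=c_0\mp c_1\sin\vartheta$. By (12), (13), and (15),
$$
I[cu]\simeq(c_0h-ic_1h'/R)\otimes u,
$$
with $c_0,c_1$ evaluated at $(\kappa+q,q/R)$. The uniform
Plancherel--Rotach formula (see \cite{Mu}) states that
$$
h=\Cal A\cos\Sigma+O(RP^{-7/2})\qquad\text{for }0\le q\le R-R^{-1/3}.
$$
We have $h_n'=\sqrt{2n}\,h_{n-1}-qh_n$ and $\pa S_0/\pa E=\vartheta$.
So, for $\omega\le\vartheta\le2\omega$, the same formula gives
$h'/R=\Cal A(\sin\vartheta\sin\Sigma+O(R^{-1}))$. Substitution proves
the lemma.
\enddemo

Let $\chi(\theta)$ be a fixed even cutoff function of $\theta/\omega$,
equal to $1$ for $|\theta|\le\omega$ and to $0$ for
$|\theta|\ge2\omega$.

\proclaim{Lemma 4} For $|\xi|\le K$ and any unit vector $u\in\Bbb C^m$
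there is a smooth $\psi_\xi\in\Cal H_p$ with
$\|\psi_\xi\|=O(K^C\omega^{1/2})$ and
$$
(L-E)\psi_\xi=I\bigl[-i\chi'(\theta)\,e^{i\phi}
\exp\bigl(\tfrac i2\sgn\theta\;\Phi_\xi\bigr)u\bigr]
+O(K^C\omega^{1/2}).
$$
\endproclaim

\demo{Proof} By linearity we may assume that $u$ is an eigenvector as
above, with $\Phi_\xi u=\varphi u$. On $\Cal L_2(\Bbb R)\otimes u$ the
operator $L_\xi=\frac12(\Pi-a_\xi)^2$ takes the form
$$
L_\xi-E=\tfrac12(-\pa_q^2+v^2-R^2),\qquad v(q)=q+\alpha(\kappa+q).
$$
Let $q_*=R+O(1)$ be the least root of $v(q)=R$. Since $v'=H_\xi$, there
is a constant $c_*>0$ such that
$$
\frac{v(q)-R}{q-q_*}\ge c_*\qquad\text{for }q\le q_*+c_*.\tag21
$$

{\it Step 1. The turning point.} We use Langer's substitution
\cite{Ol, Ch.~11}. On the interval $R/2\le q\le q_*+c_*$ put $d=q-q_*$,
$k=(v^2-R^2)/(Rd)$, and
$$
z=R^{1/3}d\,k_1,\qquad
k_1=\Bigl(\frac32\int_0^1\sqrt{\lambda\,k(q_*+\lambda d)}\,
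d\lambda\Bigr)^{2/3}.
$$
Then $z{z'}^2=v^2-R^2$. By (21), each of the functions $k$, $k_1$, and
$R^{-1/3}z'=\sqrt{k/k_1}$ lies between two positive constants and has
bounded derivatives. Put
$$
\psi=\sqrt2\,(z')^{-1/2}\operatorname{Ai}(z).
$$
Then $(L_\xi-E)\psi$ is $\psi$ times a constant multiple of the
Schwarzian derivative of $z$, which is bounded.

Let $\wt\chi(q)$ be a smooth cutoff equal to $\chi(\vartheta)$ for
$q\le R\cos\omega$, to $1$ from there up to $q_*+c_*/2$, and to $0$ for
$q\ge q_*+c_*$. We have $\psi=O((R|d|)^{-1/4})$, with an additional
factor $\exp(-\frac23z^{3/2})$ for $d>0$. Hence
$\|\wt\chi\psi\|=O(\omega^{1/2})$, and the cutoff on the right causes an
exponentially small error. Since $\wt\chi''$ is bounded,
$$
(L_\xi-E)(\wt\chi\psi)
=\frac{\chi'(\vartheta)}{R\sin\vartheta}\,\psi'+O(\omega^{1/2})
=\Cal A\chi'(\vartheta)\sin\Bigl(S-\frac\pi4\Bigr)+O(\omega^{1/2})
\tag22
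$$
in $\Cal L_2$. Here we used the asymptotics of $\operatorname{Ai}$ and
$\operatorname{Ai}'$, and
$$
S(q)=\tfrac23|z|^{3/2}=\int_q^{q_*}P(v(q'))\,dq'.
$$

{\it Step 2. The phase.} We claim that for
$\omega\le\vartheta\le2\omega$
$$
S(q)=S_0(q)+\beta(\kappa+q)\cot\vartheta+\varphi/2+O(R^{-1/2}).\tag23
$$
Take $v$ as the variable of integration. Since
$|\xi|(\kappa+v)=Y_\xi(|\xi|(\kappa+q))$, we have
$$
\frac{dq}{dv}=1+\sum_{r\ne0}g(r\xi)e^{ir|\xi|(\kappa+v)}.
$$
For $\lambda=r|\xi|$, deform the segment $[v,R]$ into two vertical
half-lines. On the one issuing from $v$ we have
$P''=O(R^{-1}\omega^{-3})$, and we integrate by parts twice. On the
other one, $P(R+i\tau)=\sqrt{-2iR\tau}\,(1+O(|\tau|/R))$. The result is
$$
\int_v^RP(v')e^{i\lambda v'}dv'
=\sqrt{\frac{\pi R}2}\frac{e^{i\lambda R}}{(i\lambda)^{3/2}}
-\Bigl(\frac{P(v)}{i\lambda}-\frac{P'(v)}{(i\lambda)^2}\Bigr)
e^{i\lambda v}+O(|\lambda|^{-5/2}R^{-1/2}).
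$$
Summing over $r$, we get
$$
S=S_0(v)+\varphi/2-P(v)g_1+P'(v)g_2+O(R^{-1/2}),
$$
where $g_1,g_2$ are the first two primitives of $dq/dv-1$ in $v$ with
zero mean in $v$. We have
$$
g_1=-\alpha,\qquad g_2=-\beta-\alpha^2/2.
$$
Indeed, both the derivatives and the means are checked at once from
$dv=(1+\alpha')\,dq$ and the normalization of $\beta$. Finally,
$q=v-\alpha$, so Taylor's formula gives
$$
S_0(q)=S_0(v)+\alpha P(v)-\tfrac12\alpha^2P'(v)+O(R^{-1/2}).
$$
Since $P'(v)=-\cot\vartheta+O(R^{-1/2})$, this proves (23).

The function $\chi'$ is odd. Therefore (22), (23), and Lemma 3 give
$$
(L_\xi-E)(\wt\chi\psi\otimes u)
=I\bigl[-i\chi'(\theta)e^{i\phi_\xi}
e^{i\varphi\sgn\theta/2}u\bigr]+O(\omega^{1/2}).\tag24
$$

{\it Step 3. The other directions.} Let $G=\Op(c)$, where $c$ is
$\chi_0e^{i(\phi-\phi_\xi)}$ times a cutoff equal to $1$ for
$|\theta|\le K^{-3}$ and to $0$ for $|\theta|\ge2K^{-3}$. Then
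$\|c\|=O(K^C)$. We have $L_\xi=L_0-\Pi\cdot a_\xi+O(1)$. So
(12)--(14) and (20) give
$$
LG-GL_\xi=R\Op\bigl(c\,w\cdot(\nabla(\phi-\phi_\xi)-a+a_\xi)\bigr)
+O(K^C)=O(K^C).
$$
Put $\psi_\xi=G(\wt\chi\psi\otimes u)$. Applying $G$ to (24) and using
(12), we obtain the lemma.
\enddemo

\subhead III. Quasimodes\endsubhead
Let $D$ be the operator $-i\pa_t$ on $\Bbb C^m$-valued functions on the
circle, with the measure $dt/2\pi$ and the jump conditions
$$
f(t_\xi+0)=e^{i\Phi_\xi}f(t_\xi-0).
$$
It is selfadjoint, and its eigenvalues are the $\mu_k(M_n)$. Let $f_k$
be an orthonormal basis of eigenfunctions. Note that $|f_k(t)|=1$. Put
$\chi_*(t)=\sum_\xi\chi(t-t_\xi)$.

\proclaim{Lemma 5} For $|\mu_k|\le\omega^{-1}$ there are smooth
$\Psi_k\in\Cal H_p$ with
$$
\gathered
\Psi_k=I[(1-\chi_*)e^{i\phi}f_k]+O(K^C\omega^{1/2}),\\
(L-E-\mu_k)\Psi_k=O\bigl(K^C(1+|\mu_k|)\omega^{1/2}\bigr).
\endgathered\tag25
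$$
\endproclaim

\demo{Proof} The function
$$
\wt V=\pa_t\phi+\tfrac12|\nabla\phi-a|^2-\tfrac i2\Delta\phi+V
$$
is a trigonometric polynomial in $x$ with frequencies $|\zeta|\le K$. By
(20), its mean over $x$ is the sum over the pairs $\pm\xi$ of the means
of $(\alpha^2/2-\beta)/\sin^2\theta$, and so it vanishes. On the support
of $1-\chi_*$ we have
$|e(t)\cdot\zeta|\ge\operatorname{const}\cdot\omega$ for
$0<|\zeta|\le K$. Hence the equation $ie(t)\cdot\nabla B=\wt V$ has a
tame solution $B$ there. By (14) and (20),
$$
(L-E-\mu_k)\,I[(1-\chi_*)e^{i\phi}(1+B/R)f_k]
\simeq I[i\chi_*'e^{i\phi}f_k].
$$

Near $t_\xi$ we have
$f_k=e^{i\mu_k\theta}\exp(\frac i2\sgn\theta\;\Phi_\xi)u_\xi$ with a
unit vector $u_\xi$. Let $\psi_\xi$ be given by Lemma 4 with $u=u_\xi$,
and put
$$
\Psi_k=I[(1-\chi_*)e^{i\phi}(1+B/R)f_k]+\sum_\xi\psi_\xi.
$$
In $(L-E-\mu_k)\Psi_k$ the terms with $\chi'$ cancel up to the factor
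$e^{i\mu_k\theta}-1$. By (19), what remains of each of them has norm
$O((1+|\mu_k|)\omega^{1/2})$. This proves (25).
\enddemo

Fix an absolute constant $C_1>0$, to be chosen in Lemma 6. Let $\Cal E$
be the span of the $f_k$ with $|\mu_k|\le K^{C_1}$, and define
$\Cal J\colon\Cal E\to\Cal H_p$ by $\Cal Jf_k=\Psi_k$. By (19) and (25),
the operators $\Cal J^*\Cal J-1$ and $(L-E)\Cal J-\Cal JD$ have
Hilbert--Schmidt norms at most $\omega^{1/3}$. Hence, if $\psi_j$ is an
orthonormal basis of eigenfunctions of $L$, then
$$
\sum_{|\e_j-E-\mu_k|>\omega^{1/6}}|\langle\psi_j,\Psi_k\rangle|^2
\le\omega^{1/3}.\tag26
$$

For an interval $\Omega$, let $\Omega^+$ be its closed
$\omega^{1/6}$-neighborhood. Let $N_L(\Omega)$ and $N_D(\Omega)$ be the
numbers of eigenvalues of $L-E$ and of $D$ in $\Omega$.

\proclaim{Proposition 1} For every $T$, all large $n$, and all intervals
$\Omega\subset[-T,T]$, we have $N_D(\Omega)\le N_L(\Omega^+)$.
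\endproclaim

Indeed, by (26), the map $\Cal J$ followed by the spectral projection of
$L-E$ for $\Omega^+$ is injective on the span of the $f_k$ with
$\mu_k\in\Omega$.

\definition{Definition} A sequence $M_n\in U(m)$ is {\it attached\/} to
$L$ if for all $T,\eta>0$ the following holds for all $n$ outside a set
of density zero. For every interval $\Omega\subset[-T,T]$, the
$\eta$-neighborhood of $n+\frac12+\Omega$ contains at least as many
$\e_j(p)$ as $\Omega$ contains numbers $\mu_k(M_n)$.
\enddefinition

Thus for $H>0$ the sequence (7) is attached to the original, untruncated
operator. For analytic fields the positivity can be dropped.

\proclaim{Proposition 2} Let $H$ be real-analytic. Let $\Xi$ be a finite
set such that $H_\xi\ge1/2$ for $\xi\notin\Xi$. One can replace each
$\Phi_\xi$, $\xi\in\Xi$, by a Hermitian matrix depending measurably on
$n$, $p$, and $H_\xi$ alone, so that the sequence {\rm(7)} is attached
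to $L$ for every smooth $V$.
\endproclaim

\demo{Proof} Positivity was used only for (21) and (23), so we need
these two statements for $\xi\in\Xi$. For
$\omega\le\vartheta\le2\omega$, Taylor's formula gives
$$
\frac d{dq}(S-S_0+\beta P')=(\beta-\alpha^2/2)P''+O(R^{-2}\omega^{-5}).
$$
The periodic factor has zero mean. Integrating by parts, we see that
(23) holds if we {\it define\/} $\varphi/2$ as the value of
$S-S_0+\beta P'$ at $\vartheta=\omega$. Doing so for each eigenvector of
$U_\xi$ defines the new matrix $\Phi_\xi$.

The analytic function $Y_\xi$ has finitely many critical values modulo
$2\pi$. Suppose that $|\xi|(\kappa+R)$ is at distance at least $\gamma$
from them. Then, for large $n$, $|v'|$ is bounded below on the set
$|v-R|\le\gamma/(2|\xi|)$, also after the truncation. On each component
of this set $v$ is monotone and takes the value $R$. So $q_*$ lies in
the leftmost component, and $v<R-\gamma/(2|\xi|)$ to the left of that
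component. Since $v-q$ is bounded, (21) follows with $c_*=c_*(\gamma)$.

The numbers $R_n$ are uniformly distributed modulo any period. Hence the
excluded $n$ have density $O(\gamma)$, and $\gamma$ is arbitrary.
\enddemo

\head\S5.\enspace Completeness of the quasimodes. Magnetic zones\endhead

In this section $H>0$, and we keep the conventions of \S4. The
positivity prevents eigenfunctions from concentrating at the rational
directions, as was found in \cite{MR}. We need a quantitative form of
this fact, and obtain it from a positive commutator.

\proclaim{Lemma 6} For a suitable absolute constant $C_1$ and every $T$,
each unit vector $\psi$ in the spectral subspace $|L-E|\le T$ lies
within $O(K^{-1/2})$ of $\Cal J\Cal E$.
\endproclaim

\demo{Proof} First note that if $\|c\|=O(K^C)$, then
$$
\|\Op(c)\|\le2\sup|c|+2/K.\tag27
$$
Indeed, put $\lambda=2\sup|c|+1/K$ and
$c'=\sqrt{\lambda^2-|c|^2}-\lambda$. By (12),
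$$
\Op(c)^*\Op(c)+(\lambda+\Op(c'))^*(\lambda+\Op(c'))=\lambda^2+O(K^C/R).
$$
Further, $\Pi\psi$ and $(L_0-E)\psi$ have norms $O(R)$. So (15) gives
$\Op(\chi_0^2)\psi=\psi+O(1/R)$.

Choose real functions $\chi_1(t),\chi_2(t)$ with $\chi_1^2+\chi_2^2=1$
and norms $O(K^C)$. We require that $\chi_1=1$ within $K^{-3}$ of the
resonant times, and $\chi_1=0$ at distances greater than $2K^{-3}$ from
them. Then $\langle\chi_1^2\rangle=O(1/K)$. So there is a periodic
function $F(t)=O(1/K)$ with $F'=\chi_1^2-\langle\chi_1^2\rangle$. Put
$$
c=\chi_0^2F,\qquad v=\Pi-a,\qquad
Q=\int\check c(y)e^{iy\cdot v/R}\,dy.
$$
Since $e^{iy\cdot v/R}=W_y+O(|y|/R)$, we have $Q=O(1/K)$ by (27).

From $[v_1,v_2]=iH$ we get $i[L,v]=-Hv^\perp+O(1)$. For
$0\le\lambda\le1$, conjugation by $e^{i\lambda y\cdot v/R}$ changes $H$
and $v$ by $O(|y|/R)$. So Duhamel's formula gives
$$
i[L,e^{iy\cdot v/R}]\psi
=-\frac iRHW_y\,(y\cdot\Pi^\perp)\psi+O\bigl((1+|y|)^2/R\bigr).
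$$
Integrating and using (13), we find
$$
i[L,Q]\psi=H\Op(\chi_0^2F')\psi+O(K^C/R).
$$
On the other hand, $|\langle\psi,[L,Q]\psi\rangle|\le2T\|Q\|=O(1/K)$.
Using (12) and the lower bound for $H$, we conclude that
$$
\|\Op(\chi_0\chi_1)\psi\|^2=O(1/K).
$$

Now put $G_0=\Op(\chi_0\chi_2e^{i\phi})$. Then $\|G_0\|\le3$, and by the
above
$$
\psi=G_0G_0^*\psi+O(K^{-1/2}).
$$
By (14) and (20), $LG_0-G_0L_0=O(K^C)$, whence
$(L_0-E)G_0^*\psi=O(K^C)$. Thus, up to $O(1/K)$, the vector $G_0^*\psi$
lies in the Landau levels $n+l$ with $|l|\le K^{C+1}$.

By (17) and (19), for these $l$ the vector $\Op(\chi_0e^{ilt})h$ is a
multiple of $h_{n+l}$ of norm $1+o(1)$. Hence $G_0^*\psi=I[f]+O(1/K)$,
where $f(t)$ is a trigonometric polynomial of degree at most $K^{C+1}$
with bounded $\Cal L_2$ norm. Consequently
$$
\psi=I[\chi_2e^{i\phi}f]+O(K^{-1/2}).
$$

The function $\chi_2f$ vanishes near the resonant times. So it lies in
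the domain of $D$, and $\|D(\chi_2f)\|=O(K^{C_1-1})$ for an absolute
constant $C_1$. It therefore differs by $O(1/K)$ in $\Cal L_2$ from its
projection $\sum z_kf_k$ onto $\Cal E$. Since
$(1-\chi_*)\chi_2=\chi_2$, formulas (19) and (25) give
$\psi=\sum z_k\Psi_k+O(K^{-1/2})$.
\enddemo

\demo{Proof of Theorem 3} We may assume $T\ge2$. Let
$\Omega\subset[-T,T]$, and let $\psi$ be a unit vector in the spectral
subspace of $L-E$ for $\Omega$. By Lemma 6,
$\|\Cal J^*\psi\|=1+o(1)$. By (26), the part of $\Cal J^*\psi$ with
$\mu_k\notin\Omega^+$ is $o(1)$. Hence
$$
N_L(\Omega)\le N_D(\Omega^+).\tag28
$$

Call $\lambda\in[-T,T]$ {\it free\/} if its distance from the spectrum
of $D$ exceeds $2\omega^{1/6}$. By (28) and Proposition 1, a free point
is not an eigenvalue of $L-E$, and between two free points $L-E$ and $D$
have equally many eigenvalues. So the integer
$$
\iota=\#\{j:\e_j<E+\lambda\}-\min\{k:\mu_k>\lambda\}
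$$
is the same for all free $\lambda$.

Consider the fields $1+\tau(H-1)$ and the potentials $\tau V$, where
$0\le\tau\le1$. All our estimates are uniform in $\tau$. The $\e_j$ are
continuous in $\tau$, and with our numbering so are the $\mu_k$. Hence
$\iota$ does not depend on $\tau$. For $\tau=0$ we have
$\mu_0=\dots=\mu_{m-1}=0$, and the choice $\lambda=-1/2$ gives
$\iota=mn$.

Thus, for free $\lambda$, we have $\e_{mn+k}<E+\lambda$ if and only if
$\mu_k<\lambda$. Each $\mu_k$ with $|\mu_k|\le T-1$ has free points on
both sides at distance $O(\omega^{1/6})$. This proves (10) with
$c=\delta/12$.
\enddemo

\demo{Proof of Corollaries 1 and 2} Given a large $j$, choose $n$ with
$|\e_j(p)-n|\le1$. By (10) and monotonicity, $j=mn+k$ with $\mu_k=O(1)$.
Since $\mu_k=(k-\Theta)/m+O(1)$, we get
$$
j=m\e_j+\Theta(R_n,p)+O(1).
$$
By Lemma 1a), both $\Theta$ and $\pa_R\Theta$ are $O(\sqrt R)$. Hence
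$R_n=\sqrt{2j/m}+O(R_n^{-1/2})$, and (11) follows.

Formula (9) is the Fourier series of $\Theta$ in $p$. The functions
$\cos(x-3\pi/4)$ and $\cos(2x-3\pi/4)$ have no common zero. So, if
$g(\zeta)g(2\zeta)\ne0$, the oscillation of $\Theta$ in $p$ is of the
exact order $\sqrt R$, and $\Delta_j\asymp j^{1/4}$. Since
$\e_{j+1}(p)-\e_j(p)=O(1)$, consecutive high zones overlap.

The product $g(\zeta)g(2\zeta)$ is continuous in $H$ and analytic along
segments. By Lemma 1b), it is nonzero for
$H=1+\tau(\cos\zeta\cdot x+\cos2\zeta\cdot x)$ with small $\tau\ne0$.
Hence it is nonzero on an open dense set.

If $m=1$, then $\mu_{k+1}=\mu_k+1$. So $\e_{j+1}-\e_j\to1$ uniformly in
$p$ and along the homotopy used above. For large $j$ the eigenvalue
$\e_j$ therefore stays simple along the homotopy, which deforms $\eta_j$
into the bundle of a Landau level.
\enddemo

\head\S6.\enspace Uniform distribution of the monodromy\endhead

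By the Peter--Weyl theorem, the conjugacy classes of a sequence $M_n$
are uniformly distributed in $PU(m)$ if
$$
\frac1N\sum_{n<N}\tr\tau(M_n)\to0\tag29
$$
for every nontrivial irreducible representation $\tau$ of $PU(m)$.

\proclaim{Lemma 7} If a sequence $M_n$ is attached to $L$ and satisfies
{\rm(29)}, then the spectrum has $\operatorname{CUE}(m)$ statistics.
\endproclaim

\demo{Proof} Fix $F$ and $\eta>0$, and put $T=d+1$. Let
$\Cal N(\lambda)$ be the number of $\e_j$ in $[\lambda,\lambda+T)$. By
Weyl's law $\e_j\sim j/m$, the mean of $\Cal N$ over $[0,Z]$ tends to
$mT$ as $Z\to\infty$.

Call $\lambda\in[n,n+1)$ {\it good\/} if the property of an attached
sequence holds for this $n$ with the parameters $T+1$ and $\eta$, and
$\lambda-n-\frac12$ is at distance greater than $2\eta$ from all the
$\mu_k(M_n)$. The other $\lambda$ have upper density $O(\eta)$. For good
$\lambda$ we have $\Cal N(\lambda)\ge mT$. Comparing this with the mean,
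we see that $\lambda$ is good and $\Cal N(\lambda)=mT$ outside an
exceptional set. Both the measure of this set in $[0,Z]$ and the
integral of $\Cal N$ over it are $O(\eta Z)+o(Z)$.

For nonexceptional $\lambda$, the $mT$ eigenvalues in
$[\lambda,\lambda+T)$, taken in increasing order, lie within $\eta$ of
the $mT$ points $n+\frac12+\mu_k$ in the same interval. So the sum of
$F(s_j,\dots,s_{j+d-1})$ over $\e_j\in[\lambda,\lambda+1)$ equals
$m\Gamma_F(M_n)$, with an error that tends to zero with $\eta$. We
integrate over $\lambda\in[0,Z]$, let $Z\to\infty$, and then let
$\eta\to0$. This gives (4).
\enddemo

For $m=1$ condition (29) is empty. So let $m\ge2$ and fix $\tau$. Extend
$d\tau$ complex-linearly to all $m\times m$ matrices. Put
$$
\xi_j=b_1+jb_2,\qquad U_j=U_{\xi_j},\qquad j\ge0.
$$
The directions of the $\xi_j$ turn monotonically with $j$. The operator
$d\tau(U_j)$ is normal, and the moduli of its eigenvalues do not depend
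on $j$. Let $P_j$ be the orthogonal projection onto its kernel.

\proclaim{Lemma 8} The norm $\|P_jP_{j+1}\|$ is less than $1$ and does
not depend on $j$.
\endproclaim

\demo{Proof} We have $\xi_j\wedge\xi_{j+1}=2\pi/m$. So all the pairs
$U_j,U_{j+1}$ are conjugate up to scalar factors, which gives the second
assertion. By (2),
$$
[U_\zeta,U_{\zeta'}]=2i\sin(\tfrac12\zeta\wedge\zeta')\,U_{\zeta+\zeta'}.
$$
Repeated commutators with $U_j$ turn $U_{j+1}$ into nonzero multiples of
all the $U_{k\xi_j+\xi_{j+1}}$. Commutators with $U_{j+1}$ then give all
the $U_{k\xi_j+k'\xi_{j+1}}$ with $k\not\equiv0\pmod m$. By symmetry we
also get those with $k'\not\equiv0$. These matrices span
$\frak{sl}_m$. Hence a vector fixed by $P_j$ and $P_{j+1}$ is invariant
under $\tau$, and so it is zero.
\enddemo

In the next two proofs $N\le n\le2N$ and $Z=R_N$.

\demo{Proof of Theorem 1} For $\xi=k_1b_1+k_2b_2$ write
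$|\xi|_1=|k_1|+|k_2|$. Uniformly in the random field,
$\|H_\xi-1\|_{C^1}=O(e^{-\rho|\xi|_1})$. Fix a nonrandom finite set
$\Xi$ outside which this norm is at most $1/2$. Let $M_n$ be the
sequence of Proposition 2. It does not depend on $V$, so by Lemma 7 it
suffices to prove that (29) holds almost surely.

Define $l$ by $e^{-\rho l}=Z^{-1/2}$. Let $\Cal B$ be the set of
integers $j$ with $0.6\,l\le j\le0.8\,l$. Put $z_j=\wh H(\xi_j)$ and
$\theta_j=|\xi_j|R-3\pi/4$. By Lemma 1b), for $j\in\Cal B$,
$$
\Phi_{\pm\xi_j}=-\sqrt{2\pi R}\,|\xi_j|^{-3/2}
\bigl(z_je^{\pm i\theta_j}U_j+\ov z_je^{\mp i\theta_j}U_j^*\bigr)
+O(Z^{-0.1}).\tag30
$$
A primitive vector $\xi$ strictly between $\xi_j$ and $\xi_{j+1}$ is a
combination of them with positive integer coefficients, so
$|\xi|_1\ge1.2\,l$. By Lemma 1b), the norms of the kicks at all such
vectors and their opposites add up to $O(Z^{-0.1}\log Z)$. Therefore
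$$
\tr\tau(M_n)=\tr\tau(M_+Q_+M_-Q_-)+O(Z^{-0.09}).
$$
Here $Q_\pm$ is the ordered product over $j\in\Cal B$ of the
exponentials of $i$ times the main terms in (30). The unitary matrices
$M_\pm$ do not depend on the $z_j$, $j\in\Cal B$.

Take two indices $n,n'$, and mark by primes the quantities that belong
to $n'$. Fix all the coefficients of $H$ except the $z_j$, $j\in\Cal B$.
Up to $O(Z^{-0.09})$, the product $\tr\tau(M_n)\,\ov{\tr\tau(M_{n'})}$
is a fixed linear functional, of bounded norm, of
$$
\tau(Q_+)\otimes\tau(Q_-)\otimes\ov{\tau(Q'_+)}\otimes\ov{\tau(Q'_-)}.
\tag31
$$
The order of the factors is the same in all four products. So (31) is an
ordered product of independent matrices, one for each $j\in\Cal B$. The
$j$th matrix is diagonal in a nonrandom orthonormal basis. Its
eigenvalues are
$$
\gather
\exp\bigl(-2i\sqrt{2\pi}\,|\xi_j|^{-3/2}
\operatorname{Re}(z_j\Upsilon)\bigr),\\
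\Upsilon=\sqrt R\,(\lambda_1e^{i\theta_j}+\lambda_2e^{-i\theta_j})
-\sqrt{R'}\,(\lambda_3e^{i\theta'_j}+\lambda_4e^{-i\theta'_j}),
\endgather
$$
where $\lambda_1,\dots,\lambda_4$ run over the eigenvalues of
$d\tau(U_j)$.

Suppose that $(\lambda_1,\lambda_2)\ne0$, and fix $n'$. The real or the
imaginary part of $\lambda_1e^{i\theta_j}+\lambda_2e^{-i\theta_j}$ is a
sinusoid in $R$ whose amplitude is bounded below. It spends a fraction
$O(\sqrt\gamma)$ of its period in any interval of length $\gamma$. Over
one period $\sqrt R$ changes by $O(Z^{-1/2})$, and the $R_n$ are spaced
at distances of order $1/Z$. Hence $|\Upsilon|\le Z^{0.45}$ only for a
fraction $O(Z^{-0.025})$ of the indices $n$. The case
$(\lambda_3,\lambda_4)\ne0$ is symmetric.

Thus, except for a fraction $O(Z^{-0.02})$ of the pairs $(n,n')$, we
have $|\Upsilon|>Z^{0.45}$ for all $j\in\Cal B$ and all nonzero
quadruples $(\lambda_1,\dots,\lambda_4)$. The number $z_j$ is uniform in
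a disk of radius at least $\operatorname{const}\cdot Z^{-0.4}$, and
$|\xi_j|=O(\log Z)$. So for these pairs the expectation of the $j$th
matrix is
$$
P_j\otimes P_j\otimes\ov P_j\otimes\ov P_j+o(1),
$$
uniformly in $j$, $n$, $n'$. By Lemma 8, the product of two consecutive
expectations has norm at most a constant less than $1$. The size of
$\Cal B$ is of order $\log N$, so the expectation of (31) is $O(N^{-c'})$
for some $c'>0$. Decreasing $c'$ if necessary, we obtain
$$
\Bbb E\,\Bigl|\frac1N\sum_{N\le n<sN}\tr\tau(M_n)\Bigr|^2=O(N^{-c'}),
\qquad1<s\le2.
$$
Apply the Borel--Cantelli lemma with $N=2^k$, for all rational $s$ and
all $\tau$. Since the summands are bounded, (29) follows almost surely.
\enddemo

\demo{Proof of Theorem 2} The field (8) is positive. By Proposition 1
and Lemma 7, it suffices to prove (29) for the sequence (7). After the
dilation,
$$
H=1+\sum_{j\ge0}c_j\cos\xi_j\cdot x,\qquad c_j=\frac1{3\,j!}.
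$$
So only the kicks at $\pm\xi_j$ are nonzero. For $r\ge1$, formula (5)
gives Bessel functions:
$$
g(\pm r\xi_j)=J_r(-rc_j),\qquad|J_r(rc_j)|\le(ec_j/2)^r,\qquad
J_1(c_j)\ge c_j/3.
$$
Let $j_1$ and $j_2$ be the largest integers with $j_1!\le Z^{1/4}$ and
$j_2!\le Z$. Then $j_1\to\infty$ and $j_2=o(\log Z)$. The kicks with
$j>j_2$ may be omitted, with an error $O(Z^{-1/2})$.

Decompose $\tau(e^{i\Phi_{\pm\xi_j}})$ according to the weights
$\lambda_j^\pm$ of $\tau$ for the maximal torus containing $U_j$. A
weight is a linear form in the diagonal entries, with integer
coefficients whose sum is zero. In this way $\tr\tau(M_n)$ becomes a sum
of $Z^{o(1)}$ terms. Each is a bounded constant times
$\exp(i\sqrt R\,F(R))$, where
$$
F(R)=2\sqrt{2\pi}\sum_{j\le j_2}\sum_{r\ge1}
\frac{J_r(-rc_j)}{(r|\xi_j|)^{3/2}}
\operatorname{Re}\Bigl[\bigl(\lambda_j^+(U_j^r)
+\ov{\lambda_j^-(U_j^r)}\bigr)e^{i(r|\xi_j|R-3\pi/4)}\Bigr].
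$$

Since $m$ is prime, the cyclotomic polynomial is $1+z+\dots+z^{m-1}$.
Hence $\lambda(U_j)=0$ only for the zero weight, and the projection onto
the zero weight space is $P_j$. So the terms with $\lambda_j^\pm=0$ for
all $j\le j_1$ add up to the trace of a product of contractions in which
$P_0,\dots,P_{j_1}$ are cyclically consecutive factors. By Lemma 8 this
trace tends to zero.

For any other term, let $j_0\le j_1$ be the first index with
$(\lambda_{j_0}^+,\lambda_{j_0}^-)\ne0$. Since $p=(1,0)$, the
eigenvalues of every $U_j$ are $e^{i/m}$ times $2m$th roots of unity.
Hence
$$
\lambda_{j_0}^+(U_{j_0})+\ov{\lambda_{j_0}^-(U_{j_0})}
=e^{i/m}a_++e^{-i/m}a_-,\tag32
$$
where $(a_+,a_-)\ne0$ belongs to a fixed finite set of pairs of
algebraic numbers. By Lindemann's theorem, (32) is bounded away from
zero.

Consider the family of all the functions
$$
\wt F(u)=c_{j_0}^{-1}|\xi_{j_0}|^{3/2}F(R_*+u/|\xi_{j_0}|),
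$$
for all $N$, all such terms, and all real $R_*$. It is invariant under
real translations. The frequency of the summand $(j,r)$ is at most
$r(1+j-j_0)$, and $c_j\le c_{j_0}/(j-j_0)!$. So the bound on $J_r$ shows
that the family is bounded in the strip $|\operatorname{Im}u|\le1/10$.
It is therefore precompact under locally uniform convergence.

No limit of the family is constant. Indeed, the frequency $1$ occurs
only in the summand $(j_0,1)$, whose amplitude is bounded below by (32).
If $j_0\to\infty$ along a sequence, the sum of the other summands tends
to zero on the real line. If $j_0$ is fixed, then along a subsequence
all the coefficients converge. The limit is an absolutely convergent
trigonometric series in which the frequency $1$ is present.

By compactness and analyticity there are $k_0$ and $c'>0$ such that
$$
\max_{1\le k\le k_0}|\wt F^{(k)}(u)|\ge c'
$$
for all real $u$ and all members of the family. All their derivatives
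are uniformly bounded. Van der Corput's lemma \cite{St, Ch.~VIII} now
gives, uniformly in the family,
$$
\int_0^1e^{i\varkappa\wt F(u)}\,du=O(\varkappa^{-1/k_0}),\qquad
\varkappa\to\infty.
$$

The phase $\sqrt R\,F(R)$ changes by $O(Z^{-1/2})$ from $R_n$ to
$R_{n+1}$. So we may replace the sum over $N\le n<sN$, $1<s\le2$, by the
integral with the measure $R\,dR$. Divide the range of integration into
intervals of length $1/|\xi_{j_0}|$, and freeze the factors $R$ and
$\sqrt R$ on each. These operations cause an error $O(NZ^{-1/2})$. On
each interval
$$
\varkappa=\sqrt{R_*}\,c_{j_0}|\xi_{j_0}|^{-3/2}\ge Z^{1/5}.
$$
Hence the sum of each term over $n$ is $O(NZ^{-1/(5k_0)})$. There are
only $Z^{o(1)}$ terms, and (29) follows.
\enddemo

\remark{Problem} Find the distribution of the Chern classes
$c_1(\eta_j)$ for $m\ge2$. One expects them to be governed by the
eigenbundles of $M_n(p)$, which oscillate on the scale $n^{-1/4}$ in
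$p$. Formula (10) is not accurate enough to prove this, since it does
not resolve the places where two zones nearly touch.
\endremark

\Refs
\widestnumber\key{EMM}

\ref\key BT\by M. V. Berry and M. Tabor\paper Level clustering in the
regular spectrum\jour Proc. Roy. Soc. London A\vol356\yr1977
\pages375--394\endref

\ref\key BGS\by O. Bohigas, M.-J. Giannoni, and C. Schmit\paper
Characterization of chaotic quantum spectra and universality of level
fluctuation laws\jour Phys. Rev. Lett.\vol52\yr1984\pages1--4\endref

\ref\key Da\by I. Dana\paper Classical and quantum transport in
one-dimensional periodically kicked systems\paperinfo
arXiv:1310.7854\endref

\ref\key Dl\by L. I. Danilov\paper On eigenvalues of the Landau
Hamiltonian with a periodic electric potential\paperinfo
arXiv:2601.07495\endref

\ref\key DN\by B. A. Dubrovin and S. P. Novikov\paper Ground states of a
two-dimensional electron in a periodic magnetic field\jour Soviet Phys.
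JETP\vol52\yr1980\pages511--516\endref

\ref\key Dy\by F. J. Dyson\paper Statistical theory of the energy levels
of complex systems. I\jour J. Math. Phys.\vol3\yr1962\pages140--156
\endref

\ref\key EMM\by A. Eskin, G. Margulis, and S. Mozes\paper Quadratic
forms of signature $(2,2)$ and eigenvalue spacings on rectangular
$2$-tori\jour Ann. of Math.\vol161\yr2005\pages679--725\endref

\ref\key KS\by N. M. Katz and P. Sarnak\book Random matrices, Frobenius
eigenvalues, and monodromy\publ Amer. Math. Soc.\yr1999\endref

\ref\key KI\by Y. Kawada and K. It\^o\paper On the probability
distribution on a compact group. I\jour Proc. Phys.-Math. Soc. Japan
\vol22\yr1940\pages977--998\endref

\ref\key Kl\by F. Klopp\paper Absolute continuity of the spectrum of a
Landau Hamiltonian perturbed by a generic periodic potential\paperinfo
arXiv:0904.2891\endref

\ref\key Lu\by C. Lutsko\paper Spacing statistics for a point scatterer
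on the cubic three-torus\paperinfo arXiv:2610.10031\endref

\ref\key MP\by M. M\u antoiu and R. Purice\paper The magnetic Weyl
calculus\jour J. Math. Phys.\vol45\yr2004\pages1394--1417\endref

\ref\key MR\by L. Morin and G. Rivi\`ere\paper Quantum unique ergodicity
for magnetic Laplacians on $\Bbb T^2$\paperinfo arXiv:2411.18449\endref

\ref\key Mo\by J. Moy\paper Smooth spectral statistics of random
perturbations of Schr\"odinger operators near Anosov energy levels
\paperinfo arXiv:2610.09869\endref

\ref\key Mu\by B. Muckenhoupt\paper Mean convergence of Hermite and
Laguerre series. II\jour Trans. Amer. Math. Soc.\vol147\yr1970
\pages433--460\endref

\ref\key N\by S. P. Novikov\paper Magnetic Bloch functions and vector
bundles. Typical dispersion laws and their quantum numbers\jour Soviet
Math. Dokl.\vol23\yr1981\pages298--303\endref

\ref\key NV\by S. P. Novikov and A. P. Veselov\paper Exactly solvable
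two-dimensional Schr\"odinger operators and Laplace transformations
\jour Amer. Math. Soc. Transl. Ser. 2\vol179\yr1997\finalinfo
arXiv:math-ph/0003008\endref

\ref\key Ol\by F. W. J. Olver\book Asymptotics and special functions
\publ Academic Press\yr1974\endref

\ref\key PV\by F. M. Peeters and P. Vasilopoulos\paper Quantum transport
of a two-dimensional electron gas in a spatially modulated magnetic
field\jour Phys. Rev. B\vol47\yr1993\pages1466--1473\endref

\ref\key Ro\by B. Rodgers\paper On the distribution of Rudin--Shapiro
polynomials and lacunary walks on $SU(2)$\jour Adv. Math.\vol320\yr2017
\pages993--1008\endref

\ref\key Ru\by Z. Rudnick\paper GOE statistics on the moduli space of
surfaces of large genus\jour Geom. Funct. Anal.\vol33\yr2023
\pages1581--1607\endref

\ref\key Sa\by P. Sarnak\paper Values at integers of binary quadratic
forms\jour CMS Conf. Proc.\vol21\yr1997\pages181--203\endref

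\ref\key St\by E. M. Stein\book Harmonic analysis\publ Princeton Univ.
Press\yr1993\endref

\ref\key UZ\by A. Uribe and S. Zelditch\paper Spectral statistics on
Zoll surfaces\jour Comm. Math. Phys.\vol154\yr1993\pages313--346\endref

\ref\key We\by A. Weinstein\paper Asymptotics of eigenvalue clusters for
the Laplacian plus a potential\jour Duke Math. J.\vol44\yr1977
\pages883--892\endref

\endRefs
\enddocument
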